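\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Non-equilibrium steady states and Fourier's law\\ for a smooth Hamiltonian chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a translation invariant chain of oscillators, with a smooth and uniformly small nearest-neighbour interaction, that obeys Fourier's law. The dynamics is Hamiltonian except for two heat baths at the ends, and the interaction does not depend on the length of the chain. For every length and every pair of temperatures there is a steady state that attracts, in the time average, all absolutely continuous initial laws. At every temperature, the linear-response conductivity converges to a finite positive limit as the length diverges, and the temperature profile becomes linear. The proof starts from a chain with noise at high energies and trades this noise for Hamiltonian forces, one energy level at a time. The main estimate shows that the noise which remains forces the conductivity to converge at a rate independent of the forces already introduced.
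\end{abstract}

\section{Introduction}

The steady states of Hamiltonian chains between two heat baths are studied mainly in order to understand heat conduction. For a fixed length, their existence was proved for oscillators with strong interactions in \cite{EPR}, for three rotors by Cuneo, Eckmann and Poquet \cite{CEP}, and for four rotors in \cite{CE}. These results do not say how the heat current depends on the length.

Bonetto, Lebowitz and Rey-Bellet \cite{BLR} put the question as follows. Multiply the steady current by the length and divide by the temperature difference. Let the difference tend to zero and then the length to infinity. Is the limit finite and positive for a system with Hamiltonian bulk dynamics?

Such laws are known when noise acts in the bulk \cite{KMP,BLL,BO}, for the independent particles of the Lorentz gas \cite{LS}, and under a closure approximation \cite{BK}. For interacting deterministic systems, the results closest to ours need an auxiliary limit. Dolgopyat and Liverani \cite{DL} derive a stochastic energy exchange as the coupling vanishes. Canestrari, Liverani and Olla \cite{CLO} derive the heat equation for a chain driven by an external chaotic field whose speed grows with the length. Peng, Deng and Zou \cite{PDZ} obtain Fourier's law for a ball-piston chain, with the limit of rare collisions taken first. In this paper we answer the question for one fixed Hamiltonian.

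Each site $x=1,\dots,N$, with $N\ge2$, carries a point $z_x=(q_x,p_x)\in\R^2$. The Hamiltonian is
\begin{equation}\label{e:H}
H=\sum_{x=1}^N e_x+\sum_{x=1}^{N-1}V(z_x,z_{x+1})~,\qquad e_x=\tfrac12(p_x^2+q_x^2)~,
\end{equation}
with $V$ smooth and bounded. Its flow is complete, since $H$ has compact level sets. At rate one, the left bath draws a new value of $z_1$ from the density proportional to $e^{-H/T_L}$, the other sites being fixed. The right bath does the same to $z_N$ at temperature $T_R$. Let $A$ be the Hamiltonian vector field and $E_x^T$ the average over such a draw at site $x$. The generator is
\begin{equation}\label{e:L}
L=A+(E_1^{T_L}-1)+(E_N^{T_R}-1)~.
\end{equation}
We write $P^t$ for the semigroup and $\mu_T$ for the Gibbs measure. The heat current in a steady state $\pi$ is the power supplied by the left bath,
\[
J_N(T_L,T_R)=\pi\big(E_1^{T_L}H-H\big)~.
\]

\begin{theorem}\label{t:main}
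For every $\varepsilon>0$ there is $V\in\mathcal C^\infty(\R^4)$ with $|V|\le\varepsilon$ such that the process \eqref{e:L} has the following properties.
\begin{itemize}
\item[(i)] For all $N\ge2$ and $T_L,T_R>0$ there is an invariant probability measure $\pi$ such that $t^{-1}\int_0^t\nu P^s\,ds\to\pi$ weakly for every absolutely continuous initial law $\nu$. The current $J_N$ and the energies $\pi(e_x)$ are $\mathcal C^1$ functions of $(T_L,T_R)$.
\item[(ii)] For every $T>0$ the conductivity
\[
\kappa_N(T)=\lim_{\delta\to0}\frac{N\,J_N(T+\delta,T)}{\delta}
\]
converges as $N\to\infty$ to a limit $\kappa(T)\in(0,\infty)$.
\item[(iii)] The temperature profile is linear, in the sense that
\[
\Delta_N(T)=\max_{N^{9/10}\le x\le N-N^{9/10}}\Big|\,\partial_{T_L}\pi(e_x)\big|_{T_L=T_R=T}-\Big(1-\frac xN\Big)\,\partial_T\mu_T(e_x)\Big|\longrightarrow0~.
\]
\end{itemize}
Both limits $N\to\infty$ are locally uniform in $T$.
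\end{theorem}

\begin{remark}
The interaction is built for the purpose. It depends on momenta as well as positions, no time-reversal symmetry is imposed, and its derivatives grow very fast with the energy. The baths are of collision type rather than Langevin type. We prove nothing about the conductivity of the cosine rotor chain, and we do not treat the limit $N\to\infty$ at a fixed non-zero temperature difference.
\end{remark}

The obstacle in \cite{CEP} is that a rotor with much energy spins almost freely and separates its neighbours. Here this behaviour is the main tool. In our approximating models, a site of high energy cuts the Hamiltonian dynamics into two independent parts, which gives estimates that ignore the strength of the forces. Its angle also turns at a known speed, and can serve as the time variable of a forcing that imitates noise.

Several ideas are borrowed. The successive approximations are in the spirit of Anosov and Katok \cite{AK}, and producing noise from a rapidly varying Hamiltonian goes back to stochastic acceleration \cite{KP}. The study of boundary terms on subintervals comes from Varadhan's non-gradient method \cite{Var}; see also \cite{PDZ}. The selection of a good scale is familiar from quantitative homogenisation \cite{AS}, and mobile excitations are used for constrained dynamics in \cite{GLT}. The two-stage gates of \S\ref{s:remove} resemble the ciphers of \cite{LR}.

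In \S\ref{s:models} we define the noisy models, state three propositions about them, and deduce Theorem~\ref{t:main}. In \S\ref{s:temp} we introduce a local temperature, which is used in \S\ref{s:fourier} to prove Fourier's law for the noisy models. The noise is removed in \S\ref{s:remove}. Two elementary mixing estimates are left to \S\ref{s:mix}.

\section{Noisy models and their limit}\label{s:models}

We use the coordinates $q=\sqrt{2e}\sin\theta$, $p=\sqrt{2e}\cos\theta$, with $\theta\in\T=\R/2\pi\mathbb Z$ and $\theta=0$ at the origin. Then $\dot\theta=\partial_eH$ and $\dot e=-\partial_\theta H$. For $|\theta|\le\pi$ and $i\ge1$ let
\[
\rho_i(\theta)=10^i\,(1+|\theta|/\pi)~.
\]
In an ordered pair $(x,y)$ of neighbouring sites we call $x$ the \emph{driver} and $y$ the \emph{receiver}. We set
\[
O_i^{\rm rad}=\{\rho_i(\theta_x)<e_x<10^{i+3},\ e_y<\rho_{i+1}(\theta_y)\}~,\qquad O_i^{\rm ang}=O_i^{\rm rad}\cap\{e_y<10^i\}~.
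\]

\begin{definition}\label{d:model}
A \emph{model of rank} $j\ge1$ consists of a smooth $V$ with $\sup|V|<\frac14$ and of sets $\Theta_i\subset\T$, $i\ge j$. Each $\Theta_i$ is a finite union of closed arcs, and is empty for $i\ge j+2$. We require that $V(z,z')=0$ whenever $z$ or $z'$ belongs to one of the sets
\[
C_i=\{\theta\notin\Theta_i,\ e>\rho_i(\theta)\}~,\qquad i\ge j~.
\]
The dynamics is \eqref{e:L}, with two jumps of rate one added for each level $i\ge j$ and each ordered pair $(x,y)$ with $\theta_x\notin\Theta_i$.
\begin{itemize}
\item The \emph{radial jump} acts on $O_i^{\rm rad}$. Vary $e_y$, adjust $e_x$ so that $H$ is constant, and keep all other coordinates fixed. The new $e_y$ is uniform on the connected piece of this curve in $O_i^{\rm rad}$ that contains the present state.
\item The \emph{angular jump} is defined in the same way with $\theta_y$ and $O_i^{\rm ang}$.
\end{itemize}
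\end{definition}

During a jump the driver stays in $C_i$, where $\partial_{e_x}H=1$. Each jump is therefore an orthogonal projection in $L^2(\mu_T)$, for every $T$. At most twelve jumps are active on a bond. We write $S_b$ for their generator on the bond $(b,b+1)$, and $S=\sum_bS_b$. The choice $V=0$, $\Theta_i=\emptyset$ is a model of rank one.

The definition allows arbitrarily large derivatives of $V$. The point of the next two propositions is that their constants do not see these derivatives. Let $\cW=(1+\sum_xe_x)^2$ and $\|\varphi\|_\cW=\sup|\varphi|/\cW$.

\begin{proposition}\label{p:mix}
A model of rank $j$ has a unique invariant measure $\pi$, and $\|P^t\varphi-\pi(\varphi)\|_\cW\le Ce^{-ct}\|\varphi\|_\cW$. The quantities $\pi(\varphi)$ and $P^t\varphi/\cW$, and their first two derivatives in $(T_L,T_R)$, are bounded by $C\|\varphi\|_\cW$. The constants depend only on $j$, $N$ and a compact range of temperatures.
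\end{proposition}

\begin{proposition}\label{p:fourier}
For a model of rank $j$ there is a function $\kappa$ with $C^{-1}\le\kappa(T)\le C$ and
\[
|\kappa_N(T)-\kappa(T)|+\Delta_N(T)\le C(\log N)^{-1/6}~.
\]
The constant depends only on $j$ and a compact range of temperatures.
\end{proposition}

\begin{proposition}\label{p:remove}
Given a model of rank $j$, there are models of rank $j+1$ with interactions $V_n$ and semigroups $P_n^t$ such that $V_n\to V$ uniformly, $V_n=V$ on $\{e,e'\le10^j\}$, and
\[
\int_0^t\nu P_n^s\varphi\,ds\longrightarrow\int_0^t\nu P^s\varphi\,ds
\]
for all $N,T_L,T_R,t$, all absolutely continuous $\nu$ and all bounded continuous $\varphi$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Consider the sequence of Proposition~\ref{p:remove}. As $n\to\infty$, the following hold locally uniformly in the temperatures.
\begin{itemize}
\item[(a)] For fixed $N$, compactly supported $\nu$ and $\varphi\in\mathcal C_c$, the means $t^{-1}\int_0^t\nu P^s_n\varphi\,ds$ converge uniformly in $t\ge1$.
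\item[(b)] For fixed $N$, the invariant measure converges in the quadratic Wasserstein distance, and $J_N$ and $\pi(e_x)$ converge in $\mathcal C^1$.
\item[(c)] $\kappa_N$ and $\Delta_N$ converge uniformly in $N$.
\end{itemize}
Indeed, Proposition~\ref{p:mix} puts the means within $C/t$ of their limits, uniformly in $n$. This gives (a) and the weak convergence of the invariant measures. The bounds on $\pi(\cW)$ and on the second derivatives then give (b). For (c), use (b) when $N\le N_0$. When $N>N_0$, Proposition~\ref{p:fourier} bounds $|\kappa_N-\kappa_{N_0}|+\Delta_N$ by $C(\log N_0)^{-1/6}$, uniformly in $n$.

Start with $V^{(1)}=0$. Choose the model of rank $j+1$ so far along the sequence that $|V^{(j+1)}-V^{(j)}|\le2^{-j}\varepsilon$ and that the errors in (a)--(c) are at most $2^{-j}$ for temperatures in $[2^{-j},2^j]$. In (a) and (b) we ask this only for $N\le j$ and for the first $j$ members of countable dense families of $\nu$ and $\varphi$. On the same range we also ask that $|\kappa^{(j+1)}-\kappa^{(j)}|\le2^{-j}\kappa^{(j)}$.

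The sequence $V^{(j)}$ is eventually constant on each compact set, so its limit $V$ is smooth. The model of rank $j$ has the flow of $V$ and no bulk jumps as long as all energies are below $10^j$. Its bath kernels converge in total variation to those of $V$. Its semigroup therefore converges, locally uniformly on bounded continuous functions, to the Feller semigroup \eqref{e:L}. By (b) the invariant measures converge to a measure $\pi$, which is then invariant, and $J_N$ and $\pi(e_x)$ converge in $\mathcal C^1$ to their values in $\pi$.

By (a) we may exchange the limits $j\to\infty$ and $t\to\infty$, which gives (i). By (c) we may exchange $j\to\infty$ and $N\to\infty$, which gives (ii) and (iii). The limit $\kappa$ is positive because $\prod_j(1-2^{-j})>0$.
\end{proof}

\section{Effective temperature of a site}\label{s:temp}

\subsection{Notations}

In this section and the next we fix a model of rank $j$ with $T_L=T_R=T$. The constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $j$ and a compact range of $T$. Norms and scalar products are those of $L^2(\mu)$, where $\mu=\mu_T$. Let
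\[
R=2\cdot10^{j+2}~,\qquad B=10^{j+6}~.
\]
A site is \emph{hot} if $e_x>R$. A hot site does not interact with its neighbours, and the flow preserves the set of hot sites.

For a set $I$ of sites, $\cF_I$ is the $\sigma$-field it generates and $u_I=\mu(u|\cF_I)$. We write $E_I$ for the conditional expectation given the sites \emph{outside} $I$. We set $\cE_b(u,v)=-\langle u,S_bv\rangle$ and $\cE_b(u)=\cE_b(u,u)$. The sum over the bonds of an interval $I$ is $\cE_I$, and the sum over all bonds is $\cE$.

As $V$ is bounded, $\mu$ is a Markov chain whose transition densities are bounded above and below relative to the law of a free oscillator. This has three consequences.
\begin{itemize}
\item[(M1)] Given all other sites, a site is hot with probability at least $c$, and its energy has exponential tails.
\item[(M2)] Changing the conditioning at distance $w$ from a set of sites multiplies their conditional density by $1+O(e^{-cw})$.
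\item[(M3)] For an interval $W$, we have $\|u-E_Wu\|^2\lesssim\sum_{x\in W}\|u-E_xu\|^2$.
\end{itemize}
For (M3), condition on the exterior of $W$, and let $u_x$ be the martingale obtained by revealing $W$ from left to right. Splitting off $E_{[x,x+m]}u$ and using (M2) gives
\[
\|u_x-u_{x-1}\|\le\|u-E_{[x,x+m]}u\|+Ce^{-cm}\|u_{x+m+1}-u_{x-1}\|~,
\]
with all indices restricted to $W$. Sum the squares and absorb the last term by fixing $m$ large. The first term is controlled by the Efron--Stein inequality, because $m+1$ sites have a conditional law comparable to a product.

The next lemma, proved in \S\ref{s:mix}, is our only lower bound on the noise. Let $H_b$ be the sum of the terms of $H$ that involve $z_b$ or $z_{b+1}$. Let $\Pi_b$ be the conditional expectation given $H$ and all other sites.

\begin{lemma}\label{l:pair}
We have $\|\mathbf 1_{\{H_b\ge B-1\}}(u-\Pi_bu)\|^2\lesssim\cE_b(u)$.
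\end{lemma}

\subsection{Adding energy}

The noise does nothing in a region without hot sites. We get around this by measuring how a function reacts to an \emph{added} amount of energy. The added energy makes a site hot, so it can always be moved along the chain.

Let $\xi=(Q,\theta)$ be uniform on $\Xi=[B,5B]\times\T$. The configuration $z^{x,\xi}$ is obtained from $z$ by making $z_x$ hot, with angle $\theta$, in such a way that $H$ increases by exactly $Q$. Define
\[
a_xu=a_x^\xi u=u(z^{x,\xi})-u(z)~,\qquad\partial_xu=\frac1{3B}\int a_x^\xi u\,d\xi~,\qquad\vartheta_x(u)=\mu(\partial_xu)~.
\]
Norms of functions of $(z,\xi)$ include the average over $\xi$. We have $a_xH=Q$ and $\vartheta_x(H)=1$, and we think of $\vartheta_x(u)$ as the temperature of $u$ at $x$.

If $z$ has law $\mu$, then $z^{x,\xi}$ has a bounded density relative to $\mu$, which depends only on $z_{x-1},z_x,z_{x+1}$. So $a_x$ is a bounded operator. It annihilates functions independent of $z_x$, and it commutes with $a_y$ and $E_y$ when $|x-y|\ge2$.

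\begin{lemma}\label{l:add}
For sites $x<y$ and an interval $W$,
\begin{align}
\|a_xu-a_yu\|^2&\lesssim(y-x)\,\cE_{[x,y]}(u)~,\label{e:move}\\
\|u-E_Wu\|^2&\lesssim\sum_{s\in W}\|a_su\|^2~.\label{e:poinc}
\end{align}
If $I'$ is an interval $I$ enlarged by $w$ sites on each side, then
\begin{equation}\label{e:marg}
\Var(u_I)\lesssim\sum_{s\text{ interior to }I'}\|(a_su)_{I'}\|^2+e^{-cw}\|u\|^2~.
\end{equation}
\end{lemma}

\begin{proof}
The configurations $z^{b,\xi}$ and $z^{b+1,\xi}$ have the same energy, agree outside the bond $b$, and satisfy $H_b\ge B-1$. Thus $\Pi_bu$ has the same value on both, and Lemma~\ref{l:pair} gives $\|a_bu-a_{b+1}u\|^2\lesssim\cE_b(u)$. This implies \eqref{e:move}.

By (M3) it suffices to prove \eqref{e:poinc} for one site, the others being fixed. Let $m$ be the mean of $u$ on the annulus $4B+1<e<5B-1$. From any point with $e\le3B$, the new point has a density bounded below on this annulus. Hence $\|\mathbf 1_{\{e\le3B\}}(u-m)\|\lesssim\|au\|$. On hot states the density is a constant times $e^{-e/T}$. Shifting by $Q\in[B,2B]$ therefore gives
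\[
\|\mathbf 1_{\{e>3B\}}(u-m)\|\le e^{-B/2T}\big(\|u-m\|+2\|au\|\big)~.
\]
Since $e^{-B/2T}<1$, we obtain $\|u-m\|\lesssim\|au\|$.

For \eqref{e:marg}, apply \eqref{e:poinc} to $u_{I'}$ and the interior of $I'$. What remains is a function of the two end sites, and it is handled by (M2).
\end{proof}

\subsection{Averaging}

A \emph{reservoir} is a set $K$ of even sites. We define
\[
D_K^\xi=\frac1{|K|}\sum_{y\in K}E_K\,a_y^\xi~,\qquad D_K=\frac1{3B}\int D_K^\xi\,d\xi~.
\]
Given the other sites, those of $K$ are independent. So the functions $u_y=E_{K\setminus y}u-E_Ku$, $y\in K$, are orthogonal. Since $E_Ka_yu=E_ya_yu_y$, we find
\begin{equation}\label{e:Dnorm}
\|D_Ku\|\lesssim\|D_K^\xi u\|\lesssim|K|^{-1/2}\|u\|~.
\end{equation}
Operators attached to disjoint reservoirs commute. The following lemma says that, after averaging over reservoirs, the reaction to added energy is linear in $Q$, with a coefficient that hardly depends on the nearby sites.

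\begin{lemma}\label{l:avg}
Let $K,K'$ be disjoint reservoirs of at least $r$ sites, and let $x$ be at distance at least two from both. Suppose that $x,K,K'$ lie in an interval $J$ of length $O(r)$. Then
\begin{align}
\|E_Ka_xu-D^\xi_Ku\|&\lesssim(r\,\cE_J(u))^{1/2}~,\label{e:avg1}\\
\|E_{K'}a_xD_Ku\|&\lesssim\cE_J(u)^{1/2}+\|u\|/r~,\label{e:avg2}\\
\|E_{K\cup K'}a_xu-Q\,E_{K'}D_Ku\|&\lesssim(r\,\cE_J(u))^{1/2}+\|u\|/r~.\label{e:avg3}
\end{align}
\end{lemma}

\begin{proof}
The first bound is \eqref{e:move}. For the second, write the function as $D_KE_{K'}a_xu$, and use \eqref{e:Dnorm} twice and \eqref{e:avg1} once. The same proof works with $D_K^{\xi'}$ in place of $D_K$.

Adding $(Q,\theta)$ and then $(Q',\theta')$ at $x$ is the same as adding $(Q+Q',\theta')$. So for $Q+Q'\le5B$, the function $F(\xi)=E_{K\cup K'}a_x^\xi u$ satisfies
\[
\delta F:=F(Q+Q',\theta')-F(Q,\theta)-F(Q',\theta')=E_{K'}a_x^\xi E_Ka_x^{\xi'}u~.
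\]
By the first two bounds, $\|\delta F\|$ is at most a constant times the right side of \eqref{e:avg3}.

Consider $\delta$ as an operator on scalar functions in $L^2(\Xi)$. Its kernel consists of the multiples of $Q$. Averaging $\delta F$ over $Q'\in[B,2B]$ and $\theta'$ expresses $F$ on $\{Q\le3B\}$ through $\delta F$ and a compact operator applied to $F$. The values on $\{Q>3B\}$ are controlled by these and $\delta F$. Hence $\delta$ has closed range, and
\[
\Big\|F-\frac Q{3B}\int F\,d\xi\Big\|\lesssim\|\delta F\|~.
\]
We apply this for each $z$ and conclude with \eqref{e:avg1}.
\end{proof}

\section{Conductivity of the noisy models}\label{s:fourier}

We prove Proposition~\ref{p:fourier}. We may assume that $N$ is large. Let $\alpha=1/200$ and $w=\lceil\log^2N\rceil$. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$.

\subsection{The response function}

Let $\cE_L(u,v)=\langle u-E_1u,v\rangle$ and $\cE_R(u,v)=\langle u-E_Nu,v\rangle$. Since $\|a_Nu\|^2\lesssim\cE_R(u)$, Lemma~\ref{l:add} gives
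\begin{equation}\label{e:gap}
\Var(u)\lesssim N^2\big(\cE(u)+\cE_R(u)\big)~.
\end{equation}
The operator $A$ is skew-adjoint and the rest of the generator $L$ is bounded. So there is a unique $f=f_N$ of mean zero with $Lf=E_1H-H$, that is,
\begin{equation}\label{e:f}
(A+S)f+(E_1-1)(f-H)+(E_N-1)f=0~.
\end{equation}
Pairing with $H$ and with $f$ yields
\begin{equation}\label{e:g}
g_N:=\cE_L(H-f,H)=\cE_R(f,H)=\cE(f)+\cE_L(f-H)+\cE_R(f)~.
\end{equation}
Let $f^*$ solve \eqref{e:f} with $-A$ in place of $A$. All our estimates apply to $f^*$ as well.

The derivative of $E_1^Tu$ in $T$ has mean $T^{-2}\cE_L(H,u)$. Differentiating $\pi(Lu)=0$ with respect to $T_L$, which Proposition~\ref{p:mix} permits, gives $\partial_{T_L}\pi(Lu)=-T^{-2}\cE_L(H,u)$, where $L$ is kept at temperature $T$. Energy balance gives $J_N=-\pi(E_NH-H)$, and $E_NH-H=L(H-f)$. Therefore
\begin{equation}\label{e:resp}
\kappa_N=T^{-2}Ng_N~,\qquad\partial_{T_L}\pi(e_x)=T^{-2}\langle f^*,e_x\rangle~.
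\end{equation}
By \eqref{e:g} and \eqref{e:move},
\begin{equation}\label{e:ends}
|\vartheta_1(f)-1|+|\vartheta_N(f)|\lesssim g_N^{1/2}~,\qquad|\vartheta_x(f)-\vartheta_y(f)|^2\lesssim|x-y|\,\cE_{[x,y]}(f)~.
\end{equation}
In particular $g_N\gtrsim1/N$.

\subsection{Cutting the chain}

Let $\tau$ be the first hot site in $[x,x+w]$, and define
\[
\Gamma_x^+u=\mathbf 1_{\{\tau\text{ exists}\}}\,\mu(u\,|\,\tau,z_1,\dots,z_\tau)~.
\]
By (M1), the probability that $\tau$ does not exist is negligible, whatever the conditioning outside $[x,x+w]$. The flow preserves $\tau$, and the two sides of a hot site are independent and evolve independently. Hence \emph{the orthogonal projection $\Gamma_x^+$ commutes with the flow}. It also commutes with $S_b$ for $b\le x-2$, and $S_b\Gamma_x^+=0$ for $b>x+w$.

Let $\cG_x=\cF_{[1,x-2]}$, and set
\[
\zeta_x=\Gamma_x^+\big(H-\mu(H|\cG_x)\big)~,\qquad Y_x(u)=-\sum_{b=x-1}^{x+w}\mu(\zeta_x\,S_bu\,|\,\cG_x)~.
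\]
Thus $Y_x$ is the current through the cut, given the sites to its left. The function $\zeta_x$ depends only on the sites in $[x-2,x+w]$, and $|\zeta_x|\lesssim\sum_{s=x-1}^\tau(1+e_s)$ by (M2). Jumps on the bond $b$ do not change $\zeta_x$ if $\tau<b$. By (M1) and the Cauchy--Schwarz inequality for the conditional Dirichlet forms,
\begin{equation}\label{e:Y}
\|Y_x(u)\|\lesssim\sum_{b=x-1}^{x+w}e^{-c(b-x)}\cE_b(u)^{1/2}~,\qquad\text{so that}\qquad\sum_x\|Y_x(u)\|^2\lesssim\cE(u)~.
\end{equation}

Now pair \eqref{e:f} with the flow-invariant function $\Gamma_x^+H$. The left bath contributes $g_N$ and the bulk contributes $-\mu(Y_x(f))$, up to errors due to the event that $\tau$ does not exist. Hence
\begin{equation}\label{e:current}
\mu(Y_x(f))=g_N+g_N^{1/2}\cdot(\text{negligible})~.
\end{equation}
Averaging over $x\in[N/3,N/2]$ and using \eqref{e:Y} gives $g_N\lesssim(g_N/N)^{1/2}$. With \eqref{e:gap} we have proved
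\begin{equation}\label{e:apriori}
1/N\lesssim g_N\lesssim1/N~,\qquad\|f_N\|^2\lesssim N~.
\end{equation}
We define $\Gamma_y^-$ and the corresponding current by reflection, using the last hot site in $[y-w,y]$. The mean of that current is $-g_N$, with the same error.

It remains to show that $Ng_N$ converges. We first describe a function near a cut.

\begin{lemma}\label{l:cut}
Let $J=[x-1,x+10N^{3/4}]$. If $\|u\|\lesssim N^{1/2+2\alpha}$ and $\cE_J(u)\lesssim N^{-1+\alpha}$, then
\[
\big\|\Gamma_x^+u-\mu(u|\cG_x)-\psi_x\zeta_x\big\|\lesssim N^{-1/10}~,\qquad\text{where }\psi_x=\mu(\partial_xu|\cG_x)~.
\]
\end{lemma}

\begin{proof}
Take reservoirs $K,K'\subset J$ of $r=\lceil N^{3/4}\rceil$ sites, to the right of $x+3w$. The right sides in Lemma~\ref{l:avg} are then $O(\sigma)$ with $\sigma=N^{-1/8+\alpha}$. Let $W=[x-1,x+2w-1]$, and let a prime denote conditional expectation on $\cF_{[1,x+2w]}$.

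By \eqref{e:avg2} and \eqref{e:poinc}, the function $\psi=E_W(D_Ku)'$ is within $O(w^{1/2}\sigma)$ of $(D_Ku)'$. It does not depend on the sites of $W$. So \eqref{e:avg3} gives $\|a_s(u'-\psi H')\|\lesssim w^{1/2}\sigma$ for $s\in W$, and \eqref{e:poinc} gives
\[
\big\|u'-E_Wu'-\psi\,(H'-E_WH')\big\|\lesssim w\sigma\lesssim N^{-1/10}~.
\]
Apply $\Gamma_x^+$. The functions $E_Wu'$ and $\psi$ depend only on $\cG_x$ and on $z_{x+2w}$, which is at distance at least $w$ from the cut. By (M2), up to negligible errors, $E_Wu'$ becomes $\mu(u|\cG_x)$ and the last term becomes $\mu(\psi|\cG_x)\zeta_x$. Finally $\mu(\psi|\cG_x)=\mu(D_Ku|\cG_x)$ is within $O(\sigma)$ of $\psi_x$, by \eqref{e:avg1}.
\end{proof}

\subsection{Solutions without current}

Let $N\le M\le N^{1+\alpha}$, and identify $[1,N]$ with a block of the chain of length $M$. On $\Lambda=[w,N-w]$, let $\varrho$ be the density of the Gibbs measure of the long chain relative to that of the short one. By (M2), $\varrho-1$ is uniformly negligible. We combine the two response functions so that their currents cancel:
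\[
h=f_N-\eta\,\varrho\,(f_M)_\Lambda~,\qquad\eta=g_N/g_M\lesssim M/N~.
\]
Here $(f_M)_\Lambda$ is computed in the long chain. Everything else in this subsection takes place in the short chain, and $\cE(h)$ counts only the bonds in $[2w,N-2w]$. By \eqref{e:apriori},
\[
\|h\|\lesssim N^{1/2+2\alpha}~,\qquad\cD:=\cE(h)+1/N\lesssim N^{-1+\alpha}~.
\]
By \eqref{e:current}, the mean of $Y_x(h)$ is negligible for $x$ away from the ends. The same holds for the reflected current.

Let $y<x$ be well inside $\Lambda$, and let $\Gamma=\Gamma_y^-\Gamma_x^+$. The two factors commute. If $\Psi$ is in the range of $\Gamma$ and in the domain of $A$, then \eqref{e:f} for the two chains gives $\langle h,(S-A)\Psi\rangle=0$. Since $A$ is skew-adjoint on the range of $\Gamma$, it follows that $\Gamma h$ is in its domain, and that
\begin{equation}\label{e:identity}
\cE(h,\Gamma h-\chi)=0\qquad\text{for every flow-invariant $\chi$ in the range of }\Gamma~.
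\end{equation}
The Hamiltonian forces have disappeared from this identity. We shall deduce from it that $h$ has almost no temperature drop.

\begin{lemma}\label{l:drop}
For $s,s'\in[2N^{1-\alpha},N-2N^{1-\alpha}]$,
\[
|\vartheta_s(h)-\vartheta_{s'}(h)|\lesssim(\log N)^{-1/6}(N\cD)^{1/2}~.
\]
\end{lemma}

To use \eqref{e:identity} we need a good choice of $\chi$. Let $N^{1-10\alpha}\le\ell\le N^{1-8\alpha}$ and $x=y+\ell$, and suppose that $I=[y-\ell,x+\ell]$ lies in $[N^{1-\alpha},N-N^{1-\alpha}]$. Let $I_k$ be $I$ enlarged by $kw$ sites on each side, and let $I(i)$ be $I$ enlarged by $100\cdot2^i\ell$. Put
\[
\sigma_y=\frac\ell N+\sum_{i\ge1}2^{-i}\big(\ell\,\cE_{I(i)}(h)\big)^{1/2}~,
\]
where the sum stops when $2^i\ell$ exceeds $N^{1-\alpha}/1000$. By Minkowski's inequality,
\begin{equation}\label{e:sigma}
\sum_y\sigma_y^2\lesssim\ell^2\cD~.
\end{equation}
Let $\bar H$ be the energy of the interval $I_4$ minus its mean.

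\begin{lemma}\label{l:taylor}
There is a cubic polynomial $\Phi$ such that $u=(h-\Phi(\bar H))_I$ satisfies $\|u\|\lesssim\|h\|$ and $\|u\|\lesssim\ell^{1/2}\sigma_y$.
\end{lemma}

\begin{proof}
Let $K_i$ consist of the even sites to the right of $I$ at distance in $[2^{i+1}\ell,2^{i+2}\ell)$. Write $D_i=D_{K_i}$ and $h_k=D_1\cdots D_kh$, so that $\|h_k\|\lesssim\ell^{-k/2}\|h\|$. Note that $\|h\|/\ell\lesssim\ell/N\le\sigma_y$. Apply \eqref{e:avg3} to $h$ with the reservoirs $K_{k+1},K_{k+2}$, and then apply $D_1\cdots D_k$. For $k\le3$ and $s\in I_4$ we get
\begin{equation}\label{e:step}
\|(a_sh_k-Qh_{k+1})_{I_4}\|\lesssim\ell^{-k/2}\sigma_y~.
\end{equation}

To bound $h_4$ we push its four reservoirs outwards. Let $U_i=D_iD_{i+1}D_{i+2}D_{i+3}h$. Then $U_i-U_{i+1}=D_{i+1}D_{i+2}D_{i+3}(D_i-D_{i+4})h$. By \eqref{e:move} and \eqref{e:Dnorm},
\[
\|(U_i-U_{i+1})_{I_4}\|\lesssim(2^i\ell)^{-3/2}\big(2^i\ell\,\cE_{I(i)}(h)\big)^{1/2}~.
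\]
At the last scale, $\|U_i\|\lesssim N^{-2+2\alpha}\|h\|\lesssim\ell^{-1/2}/N$. Summing over $i$ gives $\|(h_4)_{I_4}\|\lesssim\ell^{-3/2}\sigma_y$.

Now let $\Phi_4=0$, and define $\Phi_k$ by $\Phi_k'=\Phi_{k+1}$ and $\mu(\Phi_k(\bar H))=\mu(h_k)$. All $L^p$ norms of $\bar H$ are $O(\ell^{1/2})$, so the coefficient of degree $m$ of $\Phi_k$ is $O(\ell^{-(k+m)/2}\|h\|)$. For $s$ interior to $I_4$ it follows that
\[
\|a_s\Phi_k(\bar H)-Q\Phi_{k+1}(\bar H)\|\lesssim\ell^{-k/2-1}\|h\|\lesssim\ell^{-k/2}\sigma_y~.
\]
Combining this with \eqref{e:step} and \eqref{e:marg}, a downward induction from $k=4$ gives
\[
\|(h_k-\Phi_k(\bar H))_{I_k}\|\lesssim\ell^{(1-k)/2}\sigma_y~.
\]
We take $\Phi=\Phi_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:drop}]
Let $u$ be as in Lemma~\ref{l:taylor}. On the bonds well inside $I$ we have $\cE_b(u)\le\cE_b(h)$. The function $\chi=\Gamma\Phi(\bar H)$ depends only on the two cut sites and on the energy between them. It is invariant under the flow and under the jumps on the bonds $y<b<x-1$. Since $\Gamma h-\chi=\Gamma u$, the identity \eqref{e:identity} reads
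\begin{equation}\label{e:energy}
\sum_{b=y+1}^{x-2}\cE_b(\Gamma h)=-\sum_{b\ge x-1}\cE_b(h,\Gamma u)-\sum_{b\le y}\cE_b(h,\Gamma u)~.
\end{equation}
The two sums on the right are estimated in the same way, and we treat the first. Write $Y_x=Y_x(h)$. By Lemma~\ref{l:cut} applied to $u$, the sum equals
\[
\langle Y_x,\Gamma_y^-\psi_x\rangle+O\Big(N^{-1/10}\sum_{b=x-1}^{x+w}\cE_b(h)^{1/2}\Big)~.
\]

We need two facts about $\psi_x$. First, \eqref{e:Dnorm} and \eqref{e:avg1}, with a reservoir of about $\ell/10$ sites in $I$ to the right of $x$, give
\[
\|\psi_x\|\lesssim\sigma_y~.
\]
Second, $\psi_x$ depends little on the zone $Z=[x-\ell/w,x-2]$. To see this, take reservoirs of about $r=\ell w^{-1/3}$ sites to the right of $x+3w$. By \eqref{e:avg1}, $\psi_x$ is within $O(w^{-1/6}\sigma_y)$ of $\mu(D_Ku|\cG_x)$. By \eqref{e:marg} and \eqref{e:avg2},
\[
\Var\big((D_Ku)_Z\big)\lesssim\frac\ell w\Big(\frac{\sigma_y^2}\ell+\frac{\ell\sigma_y^2}{r^2}\Big)\lesssim w^{-1/3}\sigma_y^2~.
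\]
Thus $\Var((\psi_x)_Z)\lesssim w^{-1/3}\sigma_y^2$.

Let $Y_x^d$ be the conditional expectation of $Y_x$ on $\cF_{[x-d,x-2]}$. The function $\Gamma_y^-\psi_x$ depends only on the sites in $[x-2\ell,x-2]$. So we may replace $Y_x$ by $Y_x^{2\ell}$, which we split as $(Y_x^{2\ell}-Y_x^{\ell/w})+Y_x^{\ell/w}$. The second part depends only on $Z$ and has negligible mean. Hence, up to a negligible term,
\begin{equation}\label{e:flux}
|\langle Y_x,\Gamma_y^-\psi_x\rangle|\lesssim\sigma_y\big(\|Y_x^{2\ell}-Y_x^{\ell/w}\|+w^{-1/6}\|Y_x\|\big)~.
\end{equation}

We now choose $\ell$. Its allowed range contains a geometric progression of ratio $2w$ with at least $c\log N/\log\log N$ terms. The increments $Y_x^{2\ell}-Y_x^{\ell/w}$ for different terms are orthogonal. By \eqref{e:Y}, one of these values of $\ell$ satisfies
\[
\sum_x\|Y_x^{2\ell}-Y_x^{\ell/w}\|^2\lesssim(\log N)^{-2/3}\cD~,
\]
together with the same bound for the reflected current. Sum \eqref{e:energy} over $y$, and use \eqref{e:flux}, \eqref{e:sigma} and \eqref{e:Y}:
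\[
\sum_y\sum_{b=y+1}^{y+\ell-2}\cE_b(\Gamma h)\lesssim(\log N)^{-1/3}\ell\,\cD+wN^{-1/10}(N\cD)^{1/2}\lesssim(\log N)^{-1/3}\ell\,\cD~.
\]
The last step uses $N\cD\ge1$ and $\ell\ge N^{19/20}$.

The number $\vartheta_b(h)$ is the scalar product of $h$ with a bounded function of three sites. Between the cuts it therefore differs negligibly from $\vartheta_b(\Gamma h)$. So \eqref{e:move} bounds $|\vartheta_{b+1}(h)-\vartheta_b(h)|^2$ by $C\cE_b(\Gamma h)$, up to a negligible term. Each bond in the range of the lemma occurs for $\ell-2$ values of $y$. Hence
\[
\sum_b|\vartheta_{b+1}(h)-\vartheta_b(h)|^2\lesssim(\log N)^{-1/3}\cD~,
\]
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:fourier}}

Let $N^{1+\alpha/3}\le M\le N^{1+\alpha}$, $n=\lfloor M/N\rfloor$ and $x_k=\max(kN,1)$. Apply Lemma~\ref{l:drop} to the block that ends at $x_{k+1}$. In the interior of this block, $\vartheta(h)=\vartheta(f_N)-\eta\,\vartheta(f_M)$. The layers of width $2N^{1-\alpha}$ at its ends are controlled by \eqref{e:ends}. We obtain
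\[
\big|1-\eta\big(\vartheta_{x_k}(f_M)-\vartheta_{x_{k+1}}(f_M)\big)\big|\lesssim(\log N)^{-1/6}\Big(1+\eta\,\big(N\cE_{[x_k,x_{k+1}]}(f_M)\big)^{1/2}\Big)~.
\]
Sum over $k<m$, where $m\le n$. Since $\cE(f_M)\lesssim1/M$ and $\eta\lesssim n$,
\[
\big|m-\eta\big(\vartheta_1(f_M)-\vartheta_{x_m}(f_M)\big)\big|\lesssim n(\log N)^{-1/6}~.
\]
For $m=n$, \eqref{e:ends} shows that $\eta/n=1+O((\log N)^{-1/6})$. Using the other values of $m$ as well, we conclude that
\begin{equation}\label{e:cauchy}
|Mg_M-Ng_N|+\max_x\Big|\vartheta_x(f_M)-\Big(1-\frac xM\Big)\Big|\lesssim(\log N)^{-1/6}~.
\end{equation}
Every $M\ge N^{1+\alpha/3}$ can be reached from $N$ by steps of this kind. The logarithm of the length grows geometrically along the steps, so the errors are summable. With \eqref{e:resp} and \eqref{e:apriori}, this proves the claims about $\kappa_N$.

For the profile, let $x$ be as in the definition of $\Delta_N$. Take $K,K'$ and $\sigma$ as in the proof of Lemma~\ref{l:cut}, with $u=f^*$. By \eqref{e:marg} and \eqref{e:avg2}, the conditional expectation of $D_Kf^*$ on $[x-w,x+w]$ is within $O(w^{1/2}\sigma)$ of its mean. That mean is $\vartheta_x(f^*)+O(\sigma)$. Then \eqref{e:avg3} and \eqref{e:marg} give
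\[
\Var\big((f^*-\vartheta_x(f^*)H)_{\{x\}}\big)\lesssim w^2\sigma^2~.
\]
Therefore $T^{-2}\langle f^*,e_x\rangle=\vartheta_x(f^*)\,\partial_T\mu_T(e_x)+O(N^{-1/10})$. The bound on $\Delta_N$ now follows from \eqref{e:resp} and from \eqref{e:cauchy} for $f^*$. \qed

\section{Removing one level of noise}\label{s:remove}

We prove Proposition~\ref{p:remove} by three successive approximations of the jumps of level $j$. The quantities in that proposition are continuous in $\nu$, $\varphi$, $t$ and the temperatures, uniformly over the models. So countably many tests suffice, and the three limits can be combined by a diagonal argument.

Each process below follows the flow of $H$ between \emph{events}, which are jumps or passages of a driver through a prescribed angle. We prove convergence in law of the successive events by induction on their number. This gives convergence of the state at each fixed time. The induction requires that the events of the limit process be isolated, and that the transition kernels converge at the states it visits, also when these states are slightly perturbed.

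Each limit process preserves the Gibbs measure when $T_L=T_R$. Its states at passages are then distributed according to the flux of that measure through the corresponding section, and this flux is finite. For other temperatures and absolutely continuous initial laws, the law of the path on a bounded time interval is absolutely continuous with respect to the stationary one. Thus events are almost surely isolated, and Lebesgue-null sets of states, in phase space or on a section, can be ignored. In particular, by Sard's theorem we may assume that the intervals used in a jump end transversally, so that they depend continuously on the state.

\subsection{Gates}

Let $\gamma=2\pi/m$ with $m$ large, and set
\[
\Sigma^+=\gamma\mathbb Z\setminus\Theta_j~,\qquad\Sigma^-=\gamma(\mathbb Z+\tfrac12)\setminus\Theta_j~.
\]
For $\sigma\in\Sigma^\pm$ and $y=x\pm1$, let $O_\sigma$ be the open set of $(e_x,z_y)$ obtained from $O_j^{\rm rad}\cap\{\theta_x=\sigma\}$ by removing $\{e_y=0\}$ and $\{\theta_y\in\frac\gamma2\mathbb Z,\ e_y\ge10^j\}$. The second removal keeps a receiver from being moved through one of its own gates.

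We replace the jumps of level $j$ by \emph{gates}. When $\theta_x$ passes $\sigma$, the pair goes through a radial stage and then an angular stage. In each stage, independently with probability $\gamma$, it makes the corresponding jump of Definition~\ref{d:model} with $O_\sigma$ as the allowed set.

A driver in $C_j$ turns at unit speed. It therefore meets a gate of each orientation every $\gamma$ units of time, and as $\gamma\to0$ the successful trials converge to Poisson processes of rate one. The radial jumps, and the angular jumps with $e_y<10^j$, are almost surely those of the model. An angular jump with $e_y>10^j$ moves $\theta_y$ by at most $\gamma/2$ and has no effect in the limit. So the gate process converges to the given model. From now on $\gamma$ is fixed.

\subsection{Diffusive gates}

Write $(u,v)=(\theta_y,e_y)$ in the radial stage and $(u,v)=(e_y,-\theta_y)$ in the angular stage. In both cases $(u,v)$ is a canonical pair and the stage moves $v$. We call $u$ the \emph{key}. Along the curve of the jump we have $e_x=\mathrm{const}-U(v)$, where $U$ is smooth.

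Choose the following objects.
\begin{itemize}
\item A function $\chi\in\mathcal C_c^\infty(O_\sigma)$ with $0\le\chi\le1$, such that $\{\chi>0\}$ has null boundary.
\item A smooth probability density $\omega$ with support in $(0,1)$. We take it so narrow that $\hat\omega(k)=\int\omega(s)e^{iks}ds$ satisfies $|\hat\omega(U')|\ge\frac12$ on the support of $\chi$.
\item A smooth function $F>0$ on $\T$.
\end{itemize}
In each stage we now draw $\phi_0$ uniformly from $\T$, and run for the time $F(\phi_0)^2$ the diffusion with generator
\begin{equation}\label{e:diff}
\partial_v\,d(v)\,\partial_v~,\qquad d=\tfrac14\chi^2\,|\hat\omega(U')|^2~.
\end{equation}
This kernel is symmetric with respect to $dv$. Started in $\{\chi>0\}$, it stays in that set and has no atoms.

Let $\chi=1$ on compact sets that exhaust $O_\sigma$. Let $F$ tend to infinity on an arc of relative length $\gamma$, and to zero elsewhere. For a bounded test function, the solution $G_t$ of the backward equation for \eqref{e:diff} is bounded, keeps its integral over the allowed interval, and satisfies $\int d\,|G_t'|^2dv\le C/t$. As $t\to\infty$ it thus converges to its mean, uniformly on compact subintervals. So the diffusive gates converge to those of the first step. We now fix $\chi$, $\omega$ and $F$.

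\begin{lemma}\label{l:keys}
In the process with diffusive gates, almost surely no stage of any gate sees the same key twice. Here we count all passages with $\chi>0$, on all bonds. The same is true for two independent chains taken together.
\end{lemma}

\begin{proof}
The key of the angular stage is the output of the radial stage just before it. Given the past it has no atoms, so it differs from all earlier keys.

The key of the radial stage is the value of $\theta_y$ that enters the angular stage. We may work with the stationary process at equal temperatures. The angular kernel is symmetric for the flux measure. Hence, given the state after the gate and the whole future, this value of $\theta_y$ has a law without atoms. It therefore differs from each of the countably many later keys.
\end{proof}

\subsection{Hamiltonian gates}

Let $a>0$ be small, $n=\lfloor a^{-2}\rfloor$, and let $1/\delta$ be a large integer. For each stage of each gate we take independent random functions $\phi_0,\dots,\phi_n$ of the key, with values in $\T$. Each is obtained from independent uniform values on a grid of mesh of order $\delta^{1/2}$, by smooth interpolation along shortest arcs. Then $\phi_k(u)$ is uniform and depends only on the two adjacent grid values, and $|\phi_k'|\le C\delta^{-1/2}$.

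We replace the radial stage of the gate $\sigma$ by the interaction term
\begin{equation}\label{e:gate}
a\,\chi(e_x,z_y)\,F(\phi_0(u))\sum_{k=1}^n\omega\Big(\frac{\theta_x-\sigma}\delta-k+1\Big)\cos\Big(\frac u\delta+\phi_k(u)\Big)~.
\end{equation}
For the angular stage we use the same formula with $\sigma+n\delta$ in place of $\sigma$. The same random functions are used on every bond. Let $V'$ be the sum of all these terms. It is smooth, it is $O(a)$, and it vanishes when both energies are at most $10^j$.

Add the arcs $[\sigma,\sigma+2n\delta]$ to $\Theta_{j+1}$ and $\Theta_{j+2}$. On the support of $V'$, the driver has its angle in these arcs and energy below $10^{j+3}$, while the receiver has $e_y<\rho_{j+1}(\theta_y)$. So for small $a$, the interaction $V+V'$ defines a model of rank $j+1$. We show that it converges to the process with diffusive gates as $a\to0$, provided that $\delta=\delta(a)$ tends to zero fast enough.

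\medskip\noindent\emph{The remaining jumps.}
The bath kernels change by $O(a)$ in total variation. A jump of level above $j$ has transversal endpoints, and $V'$ vanishes unless some angle lies in the shrinking arcs. Its kernel therefore also converges in total variation, uniformly over the random functions. By coupling, we may compute all these jumps with $H$. They are then independent of the random functions.

\medskip\noindent\emph{One passage.}
With probability tending to one, no jump occurs during a passage and no other gate is active. For the gates of the receiver, this follows from the choice of $O_\sigma$. The passage lasts a time $O(n\delta)$, during which the key and the other sites move by $O(n\delta)$.

Consider the $k$th term of \eqref{e:gate}. Put $s=(\theta_x-\sigma)/\delta-k+1$ and $\phi=u/\delta+\phi_k(u)$, and measure time in units of $\delta$. As $\delta\to0$, the equations for the pairs $(s,e_x)$ and $(\phi,v)$ converge, uniformly on compact sets of states, to Hamilton's equations for
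\[
e_x+U(v)+aF\,\chi(e_x,v)\,\omega(s)\cos\phi~.
\]
For small $a$ we have $\dot s>0$, so we may use $s$ as time on an energy surface. From $s=0$ to $s=1$ we obtain a Hamiltonian map of $(\phi,v)$, with
\[
v\longmapsto v+aF\chi\int_0^1\omega(s)\sin\big(\phi+sU'(v)\big)\,ds+O(a^2)~.
\]

Call the key \emph{fresh} if it is more than a few grid steps away from all keys seen earlier by this stage. In that case, given the past, the values of $\phi_0,\dots,\phi_n$ at the key are independent and uniform. The successive values of $v$ then converge to a Markov chain with independent uniform phases. Its increments are $O(a)$, with variance $2a^2F^2d(v)+O(a^3)$ and mean $a^2m(v)+O(a^3)$ for some smooth $m$.

The chain preserves $dv$, because the maps preserve area. Hence $m-F^2d'$ is constant. The maps are Hamiltonian, so the increment has integral zero over $(\phi,v)$, and the constant vanishes. A Markov chain with increments $O(a)$, whose rescaled mean and variance converge locally uniformly to the coefficients of a well-posed diffusion, converges to that diffusion \cite[\S11.2]{SV}. After $n$ steps we thus obtain \eqref{e:diff} at time $F(\phi_0)^2$.

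\medskip\noindent\emph{All passages.}
Suppose that the events up to a given stage converge in law. By Lemma~\ref{l:keys}, the key of that stage is fresh with probability tending to one. So the next event converges as well, and the induction is complete.

This proves convergence after averaging over the random functions. The same argument applies to two independent chains that share these functions, and their limits are independent. Hence the variance of $\int_0^t\nu P_n^s\varphi\,ds$ over the random functions tends to zero. Our countably many tests converge in probability, and we may select one realisation for each $a$ along which they all converge. This proves Proposition~\ref{p:remove}. \qed

\section{Mixing and irreducibility}\label{s:mix}

Only the levels $i\ge j+2$, for which $\Theta_i=\emptyset$, are used in this section.

\subsection{Proof of Lemma~\ref{l:pair}}

Fix the other sites and the value $t\ge B-1$ of $H_b$. Let $(e,\theta)$ and $(e',\theta')$ be the two sites, at least one of which is hot. Set $s=e'$ if the first is hot, and $s=t-e$ if the second is hot. These definitions agree when both are hot. The conditional law of $(\theta,\theta',s)$ is uniform on $\T^2\times(0,t)$. We write $u\approx v$ on a set if the squared $L^2$ distance there is at most a constant times the conditional Dirichlet form of $u$.

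Given the angles, choose $k$ such that
\[
\rho_k(\theta)+\rho_k(\theta')\le t<\rho_{k+1}(\theta)+\rho_{k+1}(\theta')~.
\]
Then $10^k\ge t/40>R+1$. The two radial jumps of level $k$ resample $s$ on the intervals
\[
X=\big(0,\ \min\{\rho_{k+1}(\theta'),\,t-\rho_k(\theta)\}\big)~,\qquad X'=\big(\max\{t-\rho_{k+1}(\theta),\,\rho_k(\theta')\},\ t\big)~.
\]
Each has length at least $t/40$, and their closures cover $[0,t]$.

Let $10^{i+1}\le t<10^{i+2}$. For $s<t/100$, the angular jump of level $i$ resamples $\theta'$ on the whole circle. Together with the radial jump, this shows that $u\approx m(\theta)$ on $\{s\in X\}$ for some function $m$. In the same way, $u\approx m'(\theta')$ on $\{s\in X'\}$.

The intervals $X$ and $X'$ overlap by at least $t/1000$, unless $|t-\rho_l(\theta)-\rho_l(\theta')|<t/1000$ for some $l$. When one angle is fixed, this exception concerns at most one percent of the values of the other; this is why $\rho_l$ depends on the angle. Outside the exception we have $m(\theta)\approx m'(\theta')$. Any two values of $\theta$ have $98$ percent of the values of $\theta'$ as common non-exceptional partners, and conversely. So $m$ and $m'$ are close to a common constant, and so is $u$. \qed

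\subsection{Proof of Proposition~\ref{p:mix}}

We use Harris' theorem in the form given in \cite{HM}. Suppose that $P^1\cW\le\lambda\cW+K$ with $\lambda<1$. Suppose also that, on a set $\{\cW\le K'\}$ with $K'>2K/(1-\lambda)$, the kernel $P^1$ dominates a fixed positive multiple of one probability measure. Then there is a unique invariant measure, and convergence is exponential in $\|\cdot\|_\cW$, with constants depending only on these data.

We generate the jumps with two Poisson clocks for the baths and twelve per bond, grouping the levels modulo three. A prescribed sequence of at most $2N$ rings, with no other ring in $[0,1]$, has probability bounded below.

Suppose that $e_x$ is large, that $10^{i+1}\le e_x<10^{i+2}$, and that a neighbour has $e_y<e_x/100$. The flow preserves these conditions. The interval of the radial jump of level $i$ contains $[0,e_x/10]$ and has length at most $2e_x$. Hence
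\begin{equation}\label{e:pass}
\text{the new $e_y$ has density at least $1/(2e_x)$ on $[0,e_x/10]$.}
\end{equation}

\emph{Drift.} If the total energy is large, start from the site of largest energy and move towards site $1$. At each step, either the next site already has one percent of the energy of the present one, or \eqref{e:pass} gives it that much with probability bounded below. With probability at least $c$, site $1$ thus holds a fixed fraction of the total energy and is then refreshed by the bath. Only the baths change $H$, and the energy they add in unit time has bounded moments. This gives the drift condition.

\emph{Minorisation.} Given $K'$, let $B'$ be a large power of ten and $B_x=1000^{N-x}B'$. Let the left bath put $e_1$ in $[B_1,2B_1]$. For $x=1,\dots,N-1$, use \eqref{e:pass} to put $e_{x+1}$ in $[B_{x+1},2B_{x+1}]$, and then resample $\theta_{x+1}$ on the whole circle by an angular jump of the same level.

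Call $s_1,\dots,s_N$ the energies drawn. The final energies are $s_x-s_{x+1}+r_x$ for $x<N$, and $s_N$. The $r_x$ are bounded in terms of $K'$ and $N$. They do not depend on the values drawn, since hot sites do not act on the flow of the others. The final angles are uniform and independent. So $P^1$ has a density bounded below on $\prod_x\{1.2B_x<e_x<1.8B_x\}$. Neither condition has used any derivative of $V$.

Finally, $E_1^T$ and $E_N^T$ are smooth in $T$ as bounded operators for $\|\cdot\|_\cW$, uniformly in $V$, and their derivatives annihilate constants. Duhamel's formula and the exponential convergence then bound the temperature derivatives of $P^t\varphi$, uniformly in $t$, and hence those of $\pi(\varphi)$. \qed

\end{document}
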